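\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ancient ovals for fully nonlinear flows]{Classification of ancient ovals for fully nonlinear curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

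\begin{abstract}
We classify ancient ovals, in every dimension, for flows of convex hypersurfaces by a general one-homogeneous function of the principal curvatures. A compact, uniformly parabolic ancient solution with blowdown $\R^k\times S^{n-k}$ bends quadratically in all $k$ directions and is determined, up to translation, by a positive definite $k\times k$ matrix. Neither noncollapsing nor concavity of the speed is assumed. For a standard class of convex or concave speeds every such matrix occurs, and the corresponding oval is the limit of the flows of an explicit family of ellipsoids. This extends the classification of ovals by Choi--Du--Zhao and Bamler--Lai from mean curvature flow to fully nonlinear flows, and it proves the uniqueness conjectured by Cogo, Lynch and Vi\v c\'anek Mart\'inez. The proof rests on a two-point maximum principle that replaces the analysis of the tip region.
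\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Blowups of curvature flows at singularities are ancient solutions, so a classification of ancient solutions limits the possible singularity models. For mean curvature flow the compact, noncollapsed, non-selfsimilar ones, called ancient ovals, are now completely understood. They were constructed by White, Haslhofer--Hershkovits and Du--Haslhofer \cite{Wh,HH,DH} as subsequential limits of flows of long convex bodies. Uniqueness was proved in the two-convex case by Angenent--Daskalopoulos--Sesum \cite{ADS1,ADS2}, and for bubble-sheet ovals in $\R^4$ in \cite{CDDHS}. Building on \cite{CDZhu}, Choi, Du and Zhao \cite{CDZ} showed in all dimensions that every $k$-oval, meaning an oval that bends quadratically in all $k$ directions of its asymptotic cylinder, is one of the Du--Haslhofer limits of ellipsoids.

The strongest result is that of Bamler and Lai \cite{BL1,BL2}, who classified all ancient asymptotically cylindrical mean curvature flows. In particular, they proved that every ancient oval is a $k$-oval and is determined by a positive definite matrix. Choi and Haslhofer \cite{CH} have since given a shorter proof of part of that classification.

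Much less is known when the speed is a nonlinear function of the principal curvatures, as in the work of Andrews \cite{An94,An07} and in the flow with surgery of Brendle--Huisken \cite{BH}. Symmetric ovals were constructed by Lu--Zhou and Risa--Sinestrari \cite{LZ,RS}. Cogo, Lynch and Vi\v c\'anek Mart\'inez classified the noncompact, noncollapsed, uniformly two-convex solutions, and conjectured that the oval in this class is unique \cite[Conjecture 1.4]{CLV}. To our knowledge, no uniqueness theorem for ovals is available for any nonlinear speed, even under rotational symmetry. In this paper we prove one for general speeds and for all $n$ and $k$.

Let us describe the setting. Fix $1\le k\le n-1$ and put $m=n-k$. Let $\Gamma\subset\R^n$ be an open, convex, symmetric cone containing the positive cone $\Gamma_+$ and the vector $\kappa_0=(0,\dots,0,1,\dots,1)$ with $k$ zeros. A \emph{speed} is a smooth, symmetric, one-homogeneous function $f:\Gamma\to(0,\infty)$ with $\partial_if>0$. We write $F(A)$ for $f$ evaluated at the eigenvalues of $A$. After rescaling time we may assume that $f(\kappa_0)=\frac12$, and we set $a=\partial_1f(\kappa_0)$.

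By a \emph{flow} we mean a family of closed convex sets $K_t\subset\R^{n+1}$ whose boundaries $M_t$ are smooth and move inward with speed $F(A)$, where $A$ is the second fundamental form. We always assume \emph{uniform parabolicity}: the normalized curvature vector $\kappa/|\kappa|$ stays in a compact subset of $\Gamma$. This is automatic if $\overline\Gamma_+\setminus\{0\}\subset\Gamma$. We identify ancient flows that agree for all sufficiently negative times. For compact flows this means that they agree whenever both are defined.

An ancient flow is \emph{asymptotically cylindrical} if, for every sequence $\lambda_i\to0$, a subsequence of $\lambda_iM_{t/\lambda_i^2}$ converges locally smoothly for $t<0$ to a rotation of $\R^k\times S^m(\sqrt{-t})$. If it is also compact, we call it an \emph{ancient oval}. For mean curvature flow this includes all ancient ovals in the usual sense \cite{HK}.

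For existence we need more. A speed is \emph{admissible} if both of the following hold:
\begin{enumerate}
\item[(A1)] $f$ is convex, or $f$ is concave and $\kappa\mapsto-f(\kappa_1^{-1},\dots,\kappa_n^{-1})$ is concave on $\Gamma_+$;
\item[(A2)] $\overline\Gamma_+\setminus\{0\}\subset\Gamma$, or $f$ is concave and extends continuously by zero to $\partial\Gamma$.
\end{enumerate}
Examples are $H$, $H+|A|$, the speeds $\sigma_j^{1/j}$ and $\sigma_j/\sigma_{j-1}$ for $j\le m$, and, for $k=1$, the two-harmonic mean of \cite{BH}.

\subsection{Main results}
Write the boundary of the renormalized flow $\bar K_\tau=e^{\tau/2}K_{-e^{-\tau}}$ as a graph
\[
|z|=1+v(y,\theta,\tau),\qquad (y,z)\in\R^k\times\R^{m+1},\quad\theta=z/|z| .
\]
For a symmetric $k\times k$ matrix $U$ let
\[
\phi_U(y)=-\frac1{4a}\big(\la Uy,y\ra-2a\tr U\big),
\]
and let $\phi_{U(\tau)}$ be the component of the truncated profile along these polynomials (see Section \ref{s2}). We show in Theorem \ref{asym} that every asymptotically cylindrical flow can be rotated so that $v=\phi_\Pi/|\tau|+o(1/|\tau|)$, where $\Pi$ is an orthogonal projection of $\R^k$. Moreover, on $\im\Pi$ the limit
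\begin{equation}\label{defB}
B=\lim_{\tau\to-\infty}\Big[(\Pi U(\tau)\Pi)^{-1}-(|\tau|+c_j\log|\tau|)I\Big],\qquad j=\operatorname{rank}\Pi,
\end{equation}
exists, with a constant $c_j$ that depends only on $f$, $k$ and $j$. We define the \emph{bending matrix} by $Q=e^{-B/2}$ on $\im\Pi$ and $Q=0$ on $\ker\Pi$. This invariant is modelled on the quadratic mode at $-\infty$ of Bamler--Lai. As in \cite{DZ,CDZ}, the flow is a \emph{$k$-oval} if $\Pi=I$, that is, if $Q>0$. In the statements below all flows have been rotated in this way.

\begin{theorem}[classification of ancient ovals]\label{main}
Let $f$ be any speed.
\begin{enumerate}
\item[(a)] An asymptotically cylindrical flow is compact if and only if it is a $k$-oval.
\item[(b)] Two ancient ovals with the same bending matrix differ by a space-time translation. After a translation, an ancient oval is invariant under $O(m+1)$ and under every element of $O(k)$ that commutes with $Q$.
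\item[(c)] If $f$ is admissible, then every $Q>0$ occurs. The eigenvalues of $Q/\tr Q$ give a bijection from the set of ancient ovals, modulo rigid motions, time shifts and parabolic dilations, onto $\Delta_{k-1}/\mathbf S_k$, the open $(k-1)$-simplex modulo permutations.
\end{enumerate}
\end{theorem}

Our second theorem says which ellipsoids produce a given oval. It appears to be new even for mean curvature flow, where the approximating ellipsoids in \cite{DH,CDZ} come from a topological argument and converge along a subsequence.

\begin{theorem}[explicit approximation by ellipsoids]\label{ell}
Let $f$ be admissible and let $Q>0$. As $s\to\infty$, the flows starting from
\[
E_s=\Big\{(x,z)\in\R^k\times\R^{m+1}:\ \frac1{2a}\big\la(sI-2\log Q)^{-1}x,x\big\ra+|z|^2\le1\Big\}
\]
converge smoothly on compact time intervals, after suitable parabolic dilations and time shifts, to the ancient oval with bending matrix $Q$.
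\end{theorem}

Thus the limit is governed by the differences of the squares of the long semi-axes. The ratios of these axes all tend to $1$.

The argument for Theorem \ref{main} also applies to noncompact flows.

\begin{theorem}[rigidity of noncompact flows]\label{noncpt}
Let $f$ be any speed. For every asymptotically cylindrical flow there are $b\in\ker Q$ and $T\in\R$ such that
\[
K_t+e=K_{t-\la b,e\ra}\qquad\text{for all }e\in\ker Q,
\]
whenever both times are at most $T$. The pair $(Q,b)$ determines the flow up to space-time translation. If $b\ne0$, the flow is a translating soliton. If $b=0$, it is the product of $\ker Q$ and a compact flow.
\end{theorem}

The case $k=1$ of Theorem \ref{main} gives the uniqueness asserted in \cite[Conjecture 1.4]{CLV}.

\begin{corollary}[two-convex ovals]\label{clv}
For each speed considered in \cite{CLV} there is, apart from the shrinking sphere, at most one compact, convex, noncollapsed, uniformly two-convex ancient solution, up to rigid motions, time shifts and parabolic dilations. It is $O(1)\times O(n)$-symmetric.
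\end{corollary}

These results are proved in Section \ref{s7}.

We now explain the method. To compare two ovals one has to control their difference far from the origin, where they are no longer close to a cylinder. In \cite{ADS2,CDDHS,CDZhu} this is done by weighted energy estimates in the tip region. In \cite{BL2} it is done by an induction over thresholds together with a stability estimate for the bowl soliton. Barriers serve the same purpose for the linearized translator equation in \cite{CHH}.

Our new ingredient is Proposition \ref{two} (two-point estimate). We move each point $X$ of one convex body towards a fixed long ellipsoid by the fraction $\delta|X|^d$, with $d$ large, and show that the result stays inside the other body. Hence two flows that have been $\delta$-close on a fixed ball are $C\delta(1+|X|)^{d+1}$-close everywhere. The proof uses only convexity and a one-sided Lipschitz bound for $F$. It doubles variables, as in \cite{CIL,An12}. Applied to a flow and the cylinder, the estimate gives a graphical radius. Applied to two flows, it reduces their difference to finitely many modes.

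The spectral analysis follows known patterns. It goes back to \cite{ADS1} and, for nonlinear speeds, to \cite{CLV}. The rotating frame comes from \cite{BC}, and the equation $U'\approx U^2$ from \cite{DH2,DZ}. The plan of matching a third order invariant and then removing exponentially small modes by translations is that of \cite{BL1,BL2}. Our weighted norms and the shooting argument are in the spirit of \cite{BK,MZ}.

\begin{remark}
For mean curvature flow, Theorems \ref{main} and \ref{noncpt} are due to Bamler--Lai, and our argument is a new proof that does not rely on \cite{BL1,BL2,CDZ}. For that flow Bamler--Lai also treat nonconvex weak solutions, show that their parametrization is a homeomorphism, and determine which translators exist. We do not address these three points for general speeds.
\end{remark}

\section{Preliminaries}\label{s2}

By uniform parabolicity and the convexity of $\Gamma$, there is $\Lambda\ge1$ such that
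\begin{equation}\label{lip}
F(A+sI)\le F(A)+\Lambda s\qquad\text{for all }s\ge0
\end{equation}
at every point of the cylinder and of the flows under consideration. In particular $F(I)\le\Lambda$. We fix
\[
d=600\Lambda,\qquad R=d^4,\qquad p=\frac1{2d+2},
\]
and write $\la y\ra=(1+|y|^2)^{1/2}$.

\subsection{The equation for the profile}
For a graph $|z|=r(y,\theta)$ put $q=(D_yr,r^{-1}\nabla_\theta r)$. In an orthonormal frame, $\sqrt{1+|q|^2}\,A$ is the matrix $(I+q\otimes q)^{-1/2}\,\mathsf H\,(I+q\otimes q)^{-1/2}$, where
\[
\mathsf H_{ij}=-r_{ij},\qquad
\mathsf H_{i\alpha}=-\frac{r_{i\alpha}}r+\frac{r_ir_\alpha}{r^2},\qquad
\mathsf H_{\alpha\beta}=\frac{\delta_{\alpha\beta}}r-\frac{r_{\alpha\beta}}{r^2}+\frac{2r_\alpha r_\beta}{r^3}.
\]
Latin indices refer to $\R^k$ and Greek indices to $S^m$. Let $\mathcal F[r]$ be the value of $F$ on this matrix. The flow equation is $r_t=-\mathcal F[r]$, and the renormalized equation is $r_\tau=-\mathcal F[r]+\frac12(r-y\cdot D_yr)$.

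At $A_0=\operatorname{diag}(0,I_m)$, symmetry and homogeneity give $\dot F=\operatorname{diag}(aI_k,\frac1{2m}I_m)$ and $\ddot F(A_0,\cdot)=0$. Expanding at $r=1$ we obtain
\begin{equation}\label{eqv}
v_\tau=\cL v+\cN_2(v,v)+\cN_3(v)+\cdots,
\end{equation}
where $\cN_3$ is cubic in $(v,\nabla v,\nabla^2v)$, the omitted terms vanish to fourth order, and
\begin{align*}
\cL v&=a\Delta_yv-\tfrac12y\cdot D_yv+\tfrac1{2m}\Delta_\theta v+v,\\
\cN_2(v,v)&=-\tfrac12v^2-\tfrac1mv\Delta_\theta v-\tfrac1{2m}|\nabla_\theta v|^2-\tfrac12\ddot F(\nabla^2v,\nabla^2v).
\end{align*}
We regard $\cN_2$ as a symmetric bilinear form. The form $\ddot F$ is $O(m)$-invariant, and averaging a matrix over $O(m)$ removes its mixed block and turns its spherical block into a multiple of $A_0$. Therefore
\begin{equation}\label{N2}
2\cN_2(\phi_U,w)=-\phi_U\big(w+\tfrac1m\Delta_\theta w\big)-\ddot F(D_y^2\phi_U,D_y^2w).
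\end{equation}

The operator $\cL$ is self-adjoint on $\cH=L^2(\R^k\times S^m,e^{-|y|^2/4a})$. Its unstable space $\cH_+$ is spanned by $1$, with eigenvalue $1$, and by the coordinates $y_i,\theta_\alpha$, with eigenvalue $\frac12$. Its kernel $\cH_0$ is the orthogonal sum of the space of all $\phi_U$ and the space $\cH_{\rm rot}$ of all $\zeta_\Omega=\la\Omega y,\theta\ra$, where $\Omega:\R^k\to\R^{m+1}$ is linear. All other eigenvalues are at most $-\frac1{2m}$. We write $\fp_+,\fp_0,\fp_{\rm rot},\fp_-$ for the corresponding projections.

If $w\in\cH_+\oplus\cH_0$, the last term in \eqref{N2} is constant, and it vanishes if $D_y^2w=0$. The product formulas for Hermite polynomials in $y/\sqrt{2a}$ then show that the map $w\mapsto2\cN_2(\phi_U,w)$, followed by projection to the eigenspace of $w$, acts by
\begin{equation}\label{blocks}
1,\ \theta_\alpha,\ \zeta_\Omega\mapsto0,\qquad
\la e,y\ra\mapsto\la Ue,y\ra,\qquad
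\phi_V\mapsto\phi_{UV+VU}.
\end{equation}

\subsection{Regularity}

\begin{lemma}[regularity near the cylinder]\label{reg}
Consider solutions of $r_t=-\mathcal F[r]$ on $\{|x-x_0|<1\}\times S^m\times[t_1,-1]$ that satisfy $|r-\sqrt{-t}|\le\eps$, with $\eps$ sufficiently small. At $x=x_0$ and $t=-1$ the following hold for all $j$.
\begin{enumerate}
\item[(a)] If $t_1=-2$, then any two such solutions satisfy $|\nabla^j(r^1-r^2)|\le C_j\sup|r^1-r^2|$.
\item[(b)] If $t_1\in[-2,-1]$ and $\|r-\sqrt{-t}\|_{C^i}\le C_i'\eps$ at time $t_1$ for all $i$, then $|\nabla^j(r-1)|\le C_j\eps$. Here the smallness of $\eps$ and the $C_j$ depend on the $C_i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Wang's parabolic version of Savin's theorem \cite[Theorem 1.1]{Wa}. It concerns a degenerate parabolic equation that has the solution $0$ and is smooth and uniformly parabolic near the zero $2$-jet. It states that a viscosity solution with sufficiently small supremum norm has, in the interior, small $C^2$ norm and bounded $C^{2,\alpha}$ norm.

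Extend $F$ monotonically to all symmetric matrices by $A\mapsto\inf\{F(A'):A'\ge A\}$. The theorem then applies to $r-\sqrt{-t}$ in local charts, and Schauder estimates bound all higher derivatives. So $r^1-r^2$ solves a linear, uniformly parabolic equation with smooth bounded coefficients. This gives (a).

For (b), cut off the initial values of $r-\sqrt{-t}$ outside $\{|x-x_0|<\frac12\}$ and extend them periodically in $x$. The implicit function theorem and Schauder estimates give a solution $\tilde r$ on $[t_1,-\frac12]$ with these data and with $\|\tilde r-\sqrt{-t}\|_{C^j}\le C_j\eps$. Extend the function $\tilde r$ to earlier times with the same bounds. On $\{|x-x_0|<\frac12\}$ the function $w=r-\tilde r$, extended by zero for $t<t_1$, solves $w_t=\mathcal F[\tilde r]-\mathcal F[\tilde r+w]$. Now argue as in (a).
\end{proof}

\subsection{Weighted estimates}
For functions on $\R^k\times S^m$ we write $g=\cO(\eps)$ if for every $j\ge0$ there is a constant $C_j$, independent of time, such that
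\[
|\nabla^jg|\le C_j\,\eps\,\la y\ra^{C_j}.
\]
Such bounds multiply, are preserved by differentiation and by the projections above, and imply $\|g\|_\cH=O(\eps)$.

Fix a smooth cutoff $\chi\ge0$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Let $\beta(\tau)>0$ be small and locally Lipschitz, with $0\le\beta'\le C\beta$, and suppose that
\begin{equation}\label{rad}
|\nabla^jv|\le C_j\beta\la y\ra^{d+1}\qquad\text{for }|y|\le2\beta^{-p}\text{ and all }j.
\end{equation}
The \emph{truncated profile} $\hat v=\chi(\beta^p|y|)v$ is then $\cO(\beta)$ and solves \eqref{eqv} up to an error $\cO(\beta^4)$. Indeed, the cutoff errors are supported where $2\beta^p|y|\ge1$, so they gain any power of $\beta$ at the cost of a power of $\la y\ra$. Unless stated otherwise we truncate with $\beta=1/|\tau|$. We define $U(\tau)$ by $\fp_0\hat v=\phi_U+\fp_{\rm rot}\hat v$. Changing $\chi$ or decreasing $p$ changes $U$ by $O(|\tau|^{-j})$ for every $j$.

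\begin{lemma}[linear estimates]\label{lin}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose that $g=\cO(1)$ and $\fp_-(g_\tau-\cL g)=\cO(\eps(\tau))$ for $\tau\ll0$, with $\eps$ nondecreasing. Then $\fp_-g=\cO(\eps)$.
\item[(b)] Let $\tau_2\le-1$ and $j\ge2$. Suppose that $(1-\fp_0)(g_\tau-\cL g)=\cO(|\tau|^{-j})$ on $[\tau_1,\tau_2]$, that $\fp_-g(\tau_1)=\cO(\tau_1^{-2})$, and that $\fp_+g(\tau_2)=\cO(\tau_2^{-2})$. Then
\[
(1-\fp_0)g=\cO(|\tau|^{-j}+\tau^{-2}\ell),\qquad \ell(\tau):=e^{-(\tau-\tau_1)/2m}+e^{-(\tau_2-\tau)/4},
\]
uniformly in $\tau_1,\tau_2$. This also holds for $\tau_1=-\infty$, if the condition at $\tau_1$ is replaced by $g=\cO(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $G=\cO(1)$ implies $e^{s\cL}\fp_-G=\cO(e^{-s/2m})$ for $s\ge0$. By Mehler's formula, $e^{-s}e^{s\cL}$ preserves a bound by $\la y\ra^N$, up to a constant independent of $s$. The semigroup commutes with the rotation fields of $S^m$, and $D_y^ie^{s\cL}=e^{-is/2}e^{s\cL}D_y^i$. This proves the estimate for $s\le1$. It also proves it, for all $s$, for every derivative that contains at least three derivatives in $y$. On $\{|y|\le1\}$ and for $s\ge1$, all derivatives are $O(e^{-s/2m})$ by the spectral gap and interior estimates. Taylor's formula in $y$ gives the remaining cases.

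Both assertions now follow from Duhamel's formula. We integrate $\fp_-g$ forward from $\tau_1$, or from $-\infty$, and we integrate $\fp_+g$ backward from $\tau_2$.
\end{proof}

\section{Two-point estimate and graphical radius}

The boundary of a renormalized flow moves with outward normal velocity $-F+\frac12\la X,\nu\ra$.

\begin{proposition}[two-point estimate]\label{two}
Let $\bar K^1_\tau,\bar K^2_\tau$, $\tau\in[\tau_1,\tau_2]$, be renormalized flows such that, within the ball $\{|X|\le R\}$,
\begin{equation}\label{pinch}
\{|z|\le\tfrac23\}\subset\bar K^i_\tau\subset\{|z|\le2\}.
\end{equation}
Let $\psi(X,\tau)=\delta(\tau)|X|^d$, where $\delta>0$ is smooth and $\delta'\ge-\delta$, and let
\[
D=\{(X,\tau):X\in\bar K^1_\tau,\ |X|\ge R,\ \psi\le1\}.
\]
Suppose that $\dist(X,\bar K^2_\tau)\le\psi/4$ at all points of $D$ with $|X|=R$ or $\tau=\tau_1$. Then
\[
\dist(X,\bar K^2_\tau)\le\delta(\tau)|X|^{d+1}\qquad\text{whenever }X\in\bar K^1_\tau\text{ and }|X|\ge R .
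\]
\end{proposition}

\begin{proof}
Put $|(y,z)|_*^2=d^{-2}|y|^2+9|z|^2$, and let $\mathcal E$ be the closed unit ball of this norm. Note that $|\cdot|_*\le3|\cdot|$. By \eqref{pinch} we have $2\mathcal E\subset\bar K^2_\tau$. By \eqref{pinch} and convexity, points $X=(y,z)$ of $D$ satisfy $|z|\le2|X|/R\le|X|/d$. Hence
\begin{equation}\label{thin}
|X-Z|_*\le5|X|/d\qquad\text{for }(X,\tau)\in D,\ Z\in\mathcal E .
\end{equation}
We will show that
\[
T(X,Z,\tau):=(1-\psi)X+\psi Z\in\operatorname{int}\bar K^2_\tau\qquad\text{for all }(X,\tau)\in D,\ Z\in\mathcal E .
\]
Taking $Z=0$ then gives the assertion where $\psi\le1$. Where $\psi>1$ it holds because $0\in\bar K^2_\tau$.

The inclusion is clear if $\psi=1$. It also holds if $|X-X'|\le\psi/4$ for some $X'\in\bar K^2_\tau$, since then $T=(1-\psi)X'+\psi Z'$ with $|Z'|_*\le\frac74$. Suppose that it fails somewhere. As $D$ is compact, there is a failure $(X,Z,\tau)$ with $\tau$ minimal, and there $\tau>\tau_1$, $|X|>R$ and $\psi<1$. The unrenormalized sets decrease in time, so $e^{(\sigma-\tau)/2}\bar K^1_\tau\subset\bar K^1_\sigma$ for $\sigma<\tau$. By continuity, $T(X',Z',\tau)\in\bar K^2_\tau$ for all $X'\in\bar K^1_\tau$ near $X$ and all $Z'\in\mathcal E$. Thus $Y=T(X,Z,\tau)$ lies on $\partial\bar K^2_\tau$. Let $\nu$, $A_2$ and $F_2$ be the outward normal, the second fundamental form and the speed at $Y$.

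\smallskip
\textbf{First variation.}
The point $Z$ maximizes $\la\cdot,\nu\ra$ on $\mathcal E$. Put
\[
h=\la Z,\nu\ra\in[\tfrac13,d],\qquad g=\la X-Z,\nu\ra .
\]
The second fundamental form of $\partial\mathcal E$ at $Z$ is $\zeta\mapsto h|\zeta|_*^2$. Since $2Z\in\bar K^2_\tau$, we have $(1-\psi)g=\la Y-Z,\nu\ra\ge h$. In particular,
\begin{equation}\label{hg}
h\le g\le2|X| .
\end{equation}
Let $J\xi=(1-\psi)\xi-\la\nabla\psi,\xi\ra(X-Z)$ be the differential of $T$ in $X$. As $X$ is a local maximum of $\la T,\nu\ra$ on $\bar K^1_\tau$,
\begin{equation}\label{first}
J^{T}\nu=(1-\psi)\nu-g\nabla\psi=\mu\nu_1,\qquad\mu\ge0 .
\end{equation}
Here, if $\mu>0$, then $X\in\partial\bar K^1_\tau$ and $\nu_1$ is the outward normal at $X$. In that case we write $A_1$ and $F_1$ for the second fundamental form and the speed at $X$. Since $0\in\bar K^1_\tau$,
\begin{equation}\label{radial}
0\le\la J^T\nu,X\ra=(1-\psi)(g+h)-d\psi g\le\la Y,\nu\ra-d\psi g .
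\end{equation}
With \eqref{hg}, the first inequality gives $\psi\le2/d\le\frac12$.

\smallskip
\textbf{Time variation.}
For $\sigma\le\tau$, let $X(\sigma)\in\bar K^1_\sigma$ be the normal trajectory through $X$ if $\mu>0$, and let $X(\sigma)=e^{(\sigma-\tau)/2}X$ if $\mu=0$. The curve $T(X(\sigma),Z,\sigma)$ lies in $\bar K^2_\sigma$ and reaches the boundary at $\sigma=\tau$. Therefore
\[
-F_2+\tfrac12\la Y,\nu\ra\le\la J^T\nu,X'(\tau)\ra-\psi_\tau g=-\mu F_1+\tfrac12\la J^T\nu,X\ra-\psi_\tau g,
\]
where $\mu F_1$ is read as $0$ if $\mu=0$. By \eqref{radial} and $\psi_\tau\ge-\psi$, we get
\begin{equation}\label{gain}
F_2\ge\mu F_1+(\tfrac d2-1)\psi g .
\end{equation}

Suppose that $\mu=0$. Then \eqref{first} gives $d\psi g=(1-\psi)|X|\ge|X|/2$. So $\psi\ge1/(4d)$ by \eqref{hg}, and $F_2\ge R/8$ by \eqref{gain}. On the other hand, the ellipsoid $(1-\psi)X+\psi\mathcal E$ touches $\partial\bar K^2_\tau$ from inside at $Y$, so $F_2\le9\Lambda h/\psi\le36\Lambda d^2<R/8$. This contradiction shows that $\mu>0$.

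\smallskip
\textbf{Second variation.}
Let $O$ be the rotation in the plane of $\nu_1$ and $\nu$ that takes $\nu_1$ to $\nu$. By \eqref{first},
\[
\|O-I\|=|\nu-\nu_1|\le\frac{2g|\nabla\psi|}{1-\psi}\le\frac{4d\psi g}{|X|}.
\]
Let $\xi\perp\nu_1$ be a unit vector. Both $O\xi$ and $J\xi$ are orthogonal to $\nu$, so
\[
\zeta:=\frac{O\xi-J\xi}\psi=\xi+\frac{\la\nabla\psi,\xi\ra}{\psi}(X-Z)+\frac{(O-I)\xi}{\psi}
\]
is tangent to $\partial\mathcal E$ at $Z$. By \eqref{thin}, $|\zeta|_*\le3+5+12dg/|X|$. Using \eqref{hg}, $h\le d$ and $|X|\ge d^4$, we find
\begin{equation}\label{cost}
h|\zeta|_*^2\le128h+288\,\frac{hd^2g^2}{|X|^2}\le128g+576\,\frac{d^3g}{|X|}\le129g .
\end{equation}

Move $X$ and $Z$ along the geodesics of $\partial\bar K^1_\tau$ and $\partial\mathcal E$ with velocities $\xi$ and $\zeta$. The resulting curve $T$ lies in $\bar K^2_\tau$ and has velocity $J\xi+\psi\zeta=O\xi$ at $Y$. Hence $A_2(O\xi,O\xi)\le-\la T'',\nu\ra$, that is,
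\[
A_2(O\xi,O\xi)\le\mu A_1(\xi,\xi)+\psi h|\zeta|_*^2+g\nabla^2\psi(\xi,\xi)+2\la\nabla\psi,\xi\ra\la\xi,\nu\ra .
\]
By \eqref{first} we have $(1-\psi)\la\xi,\nu\ra=g\la\nabla\psi,\xi\ra$. So the last two terms add up to at most $3d^2\psi g/|X|^2\le\psi g$. Together with \eqref{cost} this yields $O^TA_2O\le\mu A_1+130\psi g\,I$. By monotonicity, homogeneity and \eqref{lip},
\[
F_2\le\mu F_1+130\Lambda\psi g .
\]
Since $\frac d2-1>130\Lambda$, this contradicts \eqref{gain}.
\end{proof}

\begin{corollary}[propagation of closeness]\label{prop}
Let $\eps>0$ be small. Suppose that for $\sigma\in[\tau-|\log\eps|,\tau]$ two renormalized flows are graphs over $\{|y|\le R\}$, and that there
\[
|v^i|\le\tfrac13,\qquad|v^1-v^2|\le\eps e^{\tau-\sigma}.
\]
Then for $\sigma\in[\tau-1,\tau]$ every point $X$ of either set $\bar K^i_\sigma$ lies within distance $3\eps\la X\ra^{d+1}$ of the other. If the second flow is the cylinder, then at time $\tau$ the profile $v^1$ is defined and satisfies $|\nabla^jv^1|\le C_j\eps\la y\ra^{d+1}$ wherever $\eps\la y\ra^{d+1}$ is sufficiently small.
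\end{corollary}

\begin{proof}
Apply Proposition \ref{two} in both directions with $\delta(\sigma)=\eps e^{\tau-\sigma}$. At the initial time $\delta=1$, so the initial hypothesis is void.

If a ball of radius $\eta$ lies in the $\eta$-neighborhood of a closed convex set, then its center lies in the set. So if the second flow is the cylinder, the slice of $\bar K^1_\sigma$ over $y$ lies between the balls of radii $1\pm C\eps\la y\ra^{d+1}$. Now apply Lemma \ref{reg}(a) to the unrenormalized flow, dilated so that $\tau$ corresponds to $t=-1$.
\end{proof}

\section{Sharp asymptotics and the bending matrix}

\begin{theorem}[sharp asymptotics]\label{asym}
After a rotation, every asymptotically cylindrical flow satisfies \eqref{rad} with $\beta=1/|\tau|$ for $\tau\ll0$, and
\begin{equation}\label{exp}
\hat v=\frac{\phi_\Pi}{|\tau|}+\cO(|\tau|^{-7/4})
\end{equation}
for an orthogonal projection $\Pi$. Moreover, the limit \eqref{defB} exists.
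\end{theorem}

We will first work in a rotating frame, in which the truncated profile satisfies
\begin{equation}\label{eqrot}
\hat v_\tau=\cL\hat v+\cN_2(\hat v,\hat v)+\cN_3(\hat v)+\zeta_{\Omega(\tau)}+\cO(\beta^4+\beta|\Omega|).
\end{equation}
The next lemma will also be used, with $\Omega=0$, for flows of ellipsoids.

\begin{lemma}[reduced equation]\label{red}
Let $\hat v=\cO(1/|\tau|)$ solve \eqref{eqrot} with $\beta=1/|\tau|$ on $[\tau_1,\tau_2]$, and let it satisfy the end conditions of Lemma \ref{lin}(b).
\begin{enumerate}
\item[(a)] If $\Omega$ and $\fp_{\rm rot}\hat v$ are $O(\tau^{-2})$, then $\hat v=\phi_U+\cO(\tau^{-2})$.
\item[(b)] If they are $O(|\tau|^{-3})$, then
\[
U'=U^2+P(U)+O(\tau^{-4}+|\tau|^{-3}\ell).
\]
Here $P$ is an $O(k)$-equivariant homogeneous cubic polynomial that depends only on $f$ and $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Lemma \ref{lin}(b) with $j=2$. For (b), let $\Psi(U)$ be the polynomial in $y$ that is orthogonal to $\cH_0$ and solves
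\[
\cL\Psi(U)=-(1-\fp_0)\cN_2(\phi_U,\phi_U).
\]
It is quadratic in $U$. Put $g=(1-\fp_0)\hat v-\Psi(U)$. By (a), and since $U'=O(\tau^{-2})$, we have $g=\cO(\tau^{-2})$ and $g_\tau=\cL g+\cO(|\tau|^{-3})$. So Lemma \ref{lin}(b) gives
\[
\hat v=\phi_U+\Psi(U)+\cO(|\tau|^{-3}+\tau^{-2}\ell).
\]
Insert this into \eqref{eqrot} and use \eqref{blocks}. The assertion follows, with $P$ defined by $\phi_{P(U)}=\fp_0\big(2\cN_2(\phi_U,\Psi(U))+\cN_3(\phi_U)\big)$.
\end{proof}

By equivariance, $\Pi P(\Pi)\Pi=c_j\Pi$ for all orthogonal projections $\Pi$ of rank $j$. This defines the constants in \eqref{defB}.

\begin{proof}[Proof of Theorem \ref{asym}]
\textbf{The rotating frame.}
Tilting the axis of the cylinder changes the profile, to first order, by an element of $\cH_{\rm rot}$. The pairing $\la\zeta,\chi(|y|)\zeta'\ra_\cH$ is nondegenerate on that space. So for $\tau\ll0$ the implicit function theorem gives a unique axis, close to the approximate axis of $\bar K_\tau$, with respect to which
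\begin{equation}\label{gauge}
\la v,\chi(|y|)\zeta\ra_\cH=0\qquad\text{for all }\zeta\in\cH_{\rm rot}.
\end{equation}
This axis depends smoothly on $\tau$. Choose rotations $S(\tau)$ that take it to $\R^k\times\{0\}$ and satisfy $S'S^{-1}(y,z)=(-\Omega^Tz,\Omega y)$. Until the last step, $v$ denotes the profile of $S(\tau)\bar K_\tau$. It tends to zero locally smoothly. Its equation is \eqref{eqv} with the additional terms
\[
\zeta_\Omega-(1+v)^{-1}\la\Omega y,\nabla_\theta v\ra+(1+v)\la\Omega^T\theta,D_yv\ra .
\]

Put $\beta(\tau)=\sup_{\sigma\le\tau}\|v(\sigma)\|_{C^2(\{|y|\le2R\})}$. Differentiating \eqref{gauge} gives $|\Omega|\le C\beta$. Hence, for fixed $\tau$, the flow $\sigma\mapsto S(\tau)\bar K_\sigma$ has profile at most $C\beta(\tau)(1+\tau-\sigma)$ on $\{|y|\le R\}$, as long as this number is small.

If $\beta(\tau)=0$ for some $\tau$, then Corollary \ref{prop} with $\eps\to0$ shows that the flow is the cylinder, and we are done. Otherwise Corollary \ref{prop} with $\eps=C\beta(\tau)$ gives \eqref{rad}. The equation then shows that $\beta$ is locally Lipschitz with $\beta'\le C\beta$. So we may truncate with this $\beta$, and \eqref{eqrot} holds for almost every $\tau\ll0$.

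\begin{claim}[rotation modes]\label{rot}
Suppose that $\hat v_\tau=\cL\hat v+\zeta_\Omega+G+\cO(\eps)$, where $G$ does not depend on $\theta$ and $\eps(\tau)$ is nondecreasing. Then $\Omega$ and $\fp_{\rm rot}\hat v$ are $O(\eps)$.
\end{claim}

\begin{proof}
Let $u$ be $\hat v$ minus its mean over $S^m$. Then $u_\tau=\cL u+\zeta_\Omega+\cO(\eps)$, so $\fp_-u=\cO(\eps)$ by Lemma \ref{lin}(a). We have $u=\fp_+u+\fp_{\rm rot}\hat v+\fp_-u$. The first summand does not depend on $y$, so it is orthogonal to $\chi\zeta$. Since $u$ satisfies \eqref{gauge}, we get $\fp_{\rm rot}\hat v=O(\eps)$. Differentiating \eqref{gauge} gives $\la\zeta_\Omega,\chi\zeta\ra_\cH=O(\eps)$.
\end{proof}

\begin{claim}[decay]\label{decay}
We have $\beta\le C/|\tau|$.
\end{claim}

\begin{proof}
By Lemma \ref{lin}(a) and Claim \ref{rot}, the quantities $\fp_-\hat v$, $\fp_{\rm rot}\hat v$ and $\zeta_\Omega$ are $\cO(\beta^2)$. Put $\omega=\|\fp_+\hat v\|_\cH$, and let $|U|$ be the operator norm. Projecting \eqref{eqrot} and using \eqref{blocks}, we obtain
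\[
\omega'\ge\tfrac12\omega-C\beta^2,\qquad|U'-U^2|\le C\beta(\omega+\beta^2).
\]
Interpolation with \eqref{rad} gives $\|v\|_{C^2(\{|y|\le2R\})}\le\frac12\beta+C\|\hat v\|_\cH$. For $\eta\in(0,1)$ put
\[
\gamma(\tau)=\sup_{\sigma\le\tau}\max\{\omega(\sigma)/\eta,|U(\sigma)|\}.
\]
It follows that $\beta\le C\gamma$, with $C$ independent of $\eta$. Also $\gamma\to0$ as $\tau\to-\infty$. Fixing $\eta$ small, we therefore have for $\tau\ll0$
\begin{equation}\label{odi}
(\omega/\eta)'\ge\tfrac12\omega/\eta-\tfrac14\gamma,\qquad|U'-U^2|\le\tfrac12\gamma^2 .
\end{equation}

Call $\tau$ a record time if the supremum defining $\gamma(\tau)$ is attained at $\sigma=\tau$. The record times form a closed set that is unbounded below. At a record time, $-\gamma$ is not an eigenvalue of $U$. Indeed, for a corresponding unit eigenvector $e$, \eqref{odi} would give $\la Ue,e\ra<-\gamma(\tau)$ slightly earlier.

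So near a record time $\max\{\omega/\eta,|U|\}$ equals $\max\{\omega/\eta,\lambda_{\max}(U)\}$. By \eqref{odi}, this function has derivative at least $\gamma^2/4$ almost everywhere near that time. Hence slightly later times are again record times. It follows that every $\tau\ll0$ is a record time and that $\gamma'\ge\gamma^2/4$. Integrating gives $\gamma\le C/|\tau|$.
\end{proof}

\textbf{The quadratic modes.}
By Claim \ref{decay} and Corollary \ref{prop}, we may from now on truncate with $\beta=1/|\tau|$. Claim \ref{rot} and Lemma \ref{red}(a), with $\tau_1=-\infty$ and $\tau_2$ fixed, give $\hat v=\phi_U+\cO(\tau^{-2})$. So Claim \ref{rot} applies again, now with $G=\cN_2(\phi_U,\phi_U)$ and $\eps=|\tau|^{-3}$. Lemma \ref{red}(b) then gives
\begin{equation}\label{cubic}
U'=U^2+P(U)+O(\tau^{-4}).
\end{equation}

In the variable $s=\log|\tau|$, the bounded matrix $Y=|\tau|U$ solves
\[
\frac{dY}{ds}=Y-Y^2+O(e^{-s}).
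\]
Each ordered eigenvalue solves the same scalar equation almost everywhere. A bounded solution of that equation converges to $0$ or to $1$, and linearizing at these points shows that the error is $O(e^{-3s/4})$. Hence $Y-Y^2$ and $dY/ds$ are $O(e^{-3s/4})$. Therefore $Y=\Pi+O(|\tau|^{-3/4})$ for an orthogonal projection $\Pi$, which is \eqref{exp}.

On $\im\Pi$, the matrix $V=\Pi U\Pi$ satisfies $V'=V^2+c_j|\tau|^{-3}I+O(|\tau|^{-7/2})$ by \eqref{cubic}. Consequently
\[
(V^{-1})'=-\Big(1+\frac{c_j}{|\tau|}\Big)I+O(|\tau|^{-3/2}),
\]
and the limit \eqref{defB} exists.

\smallskip
\textbf{The fixed frame.}
Since $\Omega=O(|\tau|^{-3})$, we have $S(\tau)=S_\infty+O(\tau^{-2})$ for some rotation $S_\infty$. The flow $S_\infty\bar K_\tau$ satisfies \eqref{rad} with $\beta=1/|\tau|$, by Corollary \ref{prop}. Its truncated profile differs from $\hat v$ by an element of $\cH_{\rm rot}$ of size $O(\tau^{-2})$ and an error $\cO(|\tau|^{-3})$. This changes $U$ by $O(|\tau|^{-3})$, so it affects neither \eqref{exp} nor \eqref{defB}.
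\end{proof}

A space-time translation changes $\hat v$ by $\cO(e^{\tau/2})$, so it preserves $Q$. An element of $O(k)\times O(m+1)$ conjugates $Q$ by its first factor. Parabolic dilation by $\lambda$ replaces $\bar K_\tau$ by $\bar K_{\tau+2\log\lambda}$, and hence $Q$ by $\lambda Q$.

\section{The difference of two flows}

Consider two flows as in Theorem \ref{asym} with the same $\Pi$. Put
\[
w=\hat v^1-\hat v^2,\qquad W(\tau)=\sup_{\sigma\le\tau}\ \sup_{|y|\le R}|w(\cdot,\sigma)| .
\]
Apply Corollary \ref{prop} with any small $\eps>W(\tau)$. Since both graphs have small slope, it gives $|v^1-v^2|\le CW(\tau)\la y\ra^{d+1}$ for $|y|\le\frac32|\tau|^p$ and times in $[\tau-1,\tau]$. Lemma \ref{reg}(a) gives the same bound for all derivatives at time $\tau$ on $\{|y|\le|\tau|^p\}$. Subtracting the two equations, truncating, and using \eqref{exp}, we obtain for $\tau\ll0$
\begin{equation}\label{eqw}
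w=\cO(W),\qquad w_\tau=\cL w+\frac2{|\tau|}\cN_2(\phi_\Pi,w)+\cO(|\tau|^{-7/4}W).
\end{equation}
Every error here, including the cutoff error, is proportional to $W$. Corollary \ref{prop} also shows that if $W(\tau)=0$, then the two flows agree up to time $\tau$.

We split $\cH_+\oplus\cH_0$ into six spaces $\mathcal V_l$ and attach to each a rate $g_l(\tau)$:
\[
\begin{array}{c|l|c}
l&\mathcal V_l\text{ is spanned by}&g_l\\ \hline
1&\cH_{\rm rot}\text{ and the }\phi_V\text{ with }\Pi V+V\Pi=0&1\\
2&\text{the }\phi_V\text{ with }\Pi V+V\Pi=V&|\tau|^{-1}\\
3&\text{the }\phi_V\text{ with }V=\Pi V\Pi&|\tau|^{-2}\\
4&\text{the }\theta_\alpha\text{ and the }\la e,y\ra\text{ with }e\in\ker\Pi&e^{\tau/2}\\
5&\text{the }\la e,y\ra\text{ with }e\in\im\Pi&|\tau|^{-1}e^{\tau/2}\\
6&1&e^{\tau}
\end{array}
\]

\begin{proposition}[leading mode]\label{lead}
Either the two flows agree for $\tau\ll0$, or there is an $l$ such that $w/g_l$ converges locally smoothly to a nonzero element of $\mathcal V_l$ as $\tau\to-\infty$.
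\end{proposition}

\begin{proof}
We may assume that $W>0$. The argument is a version of Levinson's asymptotic integration.

By \eqref{eqw} and Lemma \ref{lin}(a), $\fp_-w=\cO(W/|\tau|)$. Interpolation gives $\sup_{|y|\le R}|w|\le\frac12W+C\|w\|_\cH$. So $W(\tau)$ is comparable to $\sup_{\sigma\le\tau}|\xi(\sigma)|$, where $\xi=(\fp_++\fp_0)w$. Moreover,
\[
\xi'=(\cL+|\tau|^{-1}\mathcal B)\xi+O(|\tau|^{-7/4}W),\qquad\mathcal B=2(\fp_++\fp_0)\cN_2(\phi_\Pi,\cdot).
\]
Choose a constant matrix $\mathcal T$ such that $[\mathcal T,\cL]$ cancels the blocks of $\mathcal B$ between different eigenspaces of $\cL$. Put $\eta=(I+\mathcal T/|\tau|)\xi$. By \eqref{blocks}, the components $\eta_i\in\mathcal V_i$ of $\eta$ satisfy
\begin{equation}\label{diag}
\Big|\Big(\frac{\eta_i}{g_i}\Big)'\Big|\le C|\tau|^{-7/4}\frac W{g_i},\qquad W(\tau)\le C\sup_{\sigma\le\tau}|\eta(\sigma)| .
\end{equation}
For $\tau\ll0$ the functions $g_i$ and $g_{i+1}/g_i$ are nondecreasing, and $g_{i+1}/g_i\to0$ as $\tau\to-\infty$.

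Suppose that $W=O(g_l)$. This is true for $l=1$. By \eqref{diag}, $\eta_l/g_l$ has a limit. For $i<l$ we have $\eta_i/g_i\to0$, and integration from $-\infty$ gives
\begin{equation}\label{low}
|\eta_i(\tau)|\le Cg_l(\tau)\int_{-\infty}^\tau|\sigma|^{-7/4}\frac W{g_l}\,d\sigma .
\end{equation}
For $i>l$, integration from a fixed time $\tau_*$ gives
\begin{equation}\label{high}
|\eta_i(\tau)|\le g_{l+1}(\tau)\Big(C(\tau_*)+C\int_\tau^{\tau_*}|\sigma|^{-7/4}\frac W{g_{l+1}}\,d\sigma\Big).
\end{equation}
Both right-hand sides are $o(g_l)$, the second by dominated convergence. Hence $w/g_l$ converges to an element of $\mathcal V_l$. If this element is nonzero, we are done.

If it is zero, then \eqref{low} also holds for $i=l$. For $\eps>0$ put $G=g_{l+1}+\eps g_l$, with $g_7=0$, and let $N=\sup_{\tau\le\tau_*}W/G<\infty$. The functions $G$ and $G/g_l$ are nondecreasing, and $G/g_{l+1}$ is nonincreasing if $l<6$. So \eqref{diag}--\eqref{high} give
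\[
N\le C(\tau_*)+C|\tau_*|^{-3/4}N,
\]
with constants independent of $\eps$, and without the term $C(\tau_*)$ if $l=6$. Fix $\tau_*$ so negative that the last term can be absorbed. If $l=6$, we get $W=0$, which was excluded. If $l<6$, we let $\eps\to0$, obtain $W=O(g_{l+1})$, and repeat the argument.
\end{proof}

By \eqref{exp}, translations change the profile as follows, locally uniformly:
\begin{equation}\label{trans}
\begin{array}{ll}
K_t+(0,z_0):&e^{\tau/2}\big(\la z_0,\theta\ra+o(1)\big),\\[2pt]
K_t+(x_0,0):&|\tau|^{-1}e^{\tau/2}\big(\frac1{2a}\la\Pi x_0,y\ra+o(1)\big),\\[2pt]
K_{t-t_0}:&e^\tau\big(\frac12t_0+o(1)\big).
\end{array}
\end{equation}

\begin{corollary}[removal of translations]\label{remove}
If $w=o(g_5)$ locally uniformly, then the two flows differ by a time shift. If $w/g_4\to\la z_0,\theta\ra$ for some $z_0$, possibly zero, then they differ by a space-time translation.
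\end{corollary}

\begin{proof}
In the first case, Proposition \ref{lead} shows that $w/g_6$ converges to a constant. By \eqref{trans}, a time shift of one flow makes this constant zero. Applying the proposition again shows that the flows then agree.

In the second case, a translation in $z$ achieves $w=o(g_4)$. Then $w/g_5$ converges to an element of $\mathcal V_5$, possibly zero. A translation along $\im\Pi$ achieves $w=o(g_5)$, and we are in the first case.
\end{proof}

\section{Existence with prescribed bending matrix}

We first record a diameter bound. Suppose that $v=\phi_I/|\tau|+o(1/|\tau|)$ on $\{|y|\le R\}$. The width of the slice of $\bar K_\tau$ over $y$, in a fixed direction of $\R^{m+1}$, is a nonnegative concave function of $y$. It drops by at least $c/|\tau|$ between $y=0$ and $|y|=1$. Since also $|z|\le|X|/d$ for $|X|\ge R$, we obtain
\begin{equation}\label{diam}
\{|X|\le\tfrac12\}\subset\bar K_\tau\subset\{|X|\le C|\tau|\}.
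\end{equation}

\begin{proposition}[existence with prescribed bending matrix]\label{exist}
Let $f$ be admissible and let $Q>0$. There is $\tau_0<0$ such that, after suitable parabolic dilations and time shifts, the flows of the ellipsoids $E_s$ have the following property. Every sequence $s_i\to\infty$ has a subsequence along which they converge smoothly, on compact subsets of $\{\tau\le\tau_0\}$, to an ancient oval with bending matrix $Q$.
\end{proposition}

\begin{proof}
\textbf{The ellipsoidal flows.}
By Andrews \cite{An94,An07}, under (A1) a smooth strictly convex hypersurface stays smooth and strictly convex until it shrinks to a point. If $f$ is concave, then $\min F/H$ is nondecreasing \cite{An94}.

The ellipsoid $E_s$ has $m+1$ equal shortest axes, so its $m$ largest principal curvatures agree at every point. Hence $F\ge\kappa_{\max}f(\kappa_0)\ge H/(2n)$ on $\partial E_s$. By (A2), the flows are therefore uniformly parabolic, uniformly in $s$, and we fix $\Lambda$ accordingly. They are invariant under $O(m+1)$ and under $x\mapsto-x$. So $\fp_{\rm rot}\hat v=0$, and $\fp_+\hat v$ is a constant $\omega(\tau)$.

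Put $B=-2\log Q$ and $G=(sI+B)^{-1}$. At a time $\tau_1$ with $|\tau_1|/s\to1$, to be specified, we start the renormalized flow from
\[
\bar K_{\tau_1}=\lambda E_s,\qquad\lambda=1+\tfrac12\tr G+\varsigma s^{-2}.
\]
The parameter $\varsigma$ will range over a bounded interval. Expanding $v=(\lambda^2-\frac1{2a}\la Gy,y\ra)^{1/2}-1$ gives
\begin{equation}\label{init}
\hat v(\tau_1)=\phi_G+\frac1{s^2}\Big(\varsigma+\frac{k|y|^2}{8a}-\frac{|y|^4}{32a^2}\Big)+\cO(s^{-3}).
\end{equation}
The term in parentheses is radial. So $U(\tau_1)=G+c's^{-2}I+O(s^{-3})$ with $c'=c'(k)$, and thus $U(\tau_1)^{-1}=(s-c')I+B+O(1/s)$. We define $\tau_1$ by $|\tau_1|+c_k\log|\tau_1|=s-c'$, and set
\[
\Xi(\tau)=U(\tau)^{-1}-(|\tau|+c_k\log|\tau|)I-B .
\]
Then $\Xi(\tau_1)=O(1/s)$.

\smallskip
\textbf{A priori estimates.}
Let $\tau_2\le\tau_0$, and suppose that on $[\tau_1,\tau_2]$
\[
\text{(i) }\sup_{|y|\le R}|v|\le\frac{C_1}{|\tau|},\qquad
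\text{(ii) }|\Xi|\le1,\qquad
\text{(iii) }|\omega|\le\frac{C_2}{\tau^2}.
\]
We choose $C_1$, then $C_2$, then $\tau_0$, and finally take $s$ large.

At time $\tau_1$, a point $X$ of $\lambda E_s$ or of the solid cylinder with $R\le|X|\le|\tau_1|^{1/d}$ is within distance $C|X|^2/s$ of the other set. So if $C_1>1+\sup_{|y|\le R}|\phi_I|$ is large enough, Proposition \ref{two} (two-point estimate) applies to the flow and the cylinder, in both directions, with $\delta=C_1/|\tau|$. Arguing as in Corollary \ref{prop}, and using Lemma \ref{reg}(b) near $\tau_1$, we obtain \eqref{rad} with $\beta=1/|\tau|$. The constants are independent of $s$, $\tau_2$ and $C_2$. Projecting \eqref{eqv} gives $|\omega'-\omega|\le C_0\tau^{-2}$, with $C_0$ independent of these as well. We take $C_2=2C_0+2$. Then
\begin{equation}\label{exit}
(\tau^2|\omega|)'>0\qquad\text{whenever equality holds in (iii).}
\end{equation}

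The number $\omega(\tau_1)$ is continuous and strictly increasing in $\varsigma$. We let $\varsigma$ range over the interval on which $\tau_1^2\omega(\tau_1)$ runs from $-C_2$ to $C_2$. By \eqref{init}, this interval is bounded independently of $s$.

By \eqref{init} and (iii), Lemma \ref{red} (reduced equation) applies with $\Omega=0$. By (ii), $U=I/|\tau|+O(\tau^{-2}\log|\tau|)$. So part (a) of the lemma gives
\begin{equation}\label{strict}
\hat v=\frac{\phi_I}{|\tau|}+\cO(|\tau|^{-3/2}).
\end{equation}
Since $P(I)=c_kI$, part (b) gives $|\Xi'|\le C(|\tau|^{-3/2}+|\tau|^{-1}\ell)$, and hence
\begin{equation}\label{Xi}
|\Xi(\tau)|\le C|\tau|^{-1/2}.
\end{equation}
If $\tau_0$ is negative enough, \eqref{strict} and \eqref{Xi} show that (i) and (ii) are strict on $[\tau_1,\tau_2]$.

\smallskip
\textbf{Shooting.}
For each $\varsigma$, let $\tau_2\le\tau_0$ be the largest time up to which (i)--(iii) hold. If $\tau_2<\tau_0$, then equality holds in (iii) at $\tau_2$. Consider the two sets of parameters for which this happens with $\omega(\tau_2)>0$ and with $\omega(\tau_2)<0$. They are disjoint. By \eqref{exit}, they are relatively open and each contains an endpoint of the interval. So they do not cover the interval, and for some $\varsigma=\varsigma(s)$ conditions (i)--(iii) hold on all of $[\tau_1,\tau_0]$. This choice fixes the dilation and the time shift.

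\smallskip
\textbf{Compactness.}
By \eqref{strict}, the bounds \eqref{diam} hold uniformly in $s$. The rest is standard; compare \cite[Section 2]{CLV}. On a compact time interval the unrenormalized bodies lie between two fixed balls, the smaller of radius $2\rho$. We have $\sum_i\partial_if\,\kappa_i^2\ge f^2/\Lambda$. So Tso's maximum principle argument \cite{Tso,An94} for $F/(\la X,\nu\ra-\rho)$ bounds $F$, and hence $|A|$, from above. The Krylov--Safonov Harnack inequality for the linear equation satisfied by $F$ bounds $F$ from below. Since $f$ is convex or concave, Krylov's $C^{2,\alpha}$ estimate and Schauder estimates bound all derivatives.

Hence the flows subconverge smoothly to a compact ancient flow that satisfies \eqref{strict} and \eqref{Xi} for all $\tau\le\tau_0$. This is an ancient oval with bending matrix $e^{-B/2}=Q$.
\end{proof}

\section{Classification and moduli space}\label{s7}

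\begin{proof}[Proof of Theorem \ref{main}]
(a) A $k$-oval is compact by \eqref{diam}. Conversely, let $0\ne e\in\ker\Pi$. By \eqref{trans}, the profiles of $K_t+e$ and $K_t$ differ by $o(g_5)$. So Corollary \ref{remove} (removal of translations) gives a number $b(e)$ such that
\begin{equation}\label{period}
K_t+e=K_{t-b(e)}\qquad\text{for }t\ll0 .
\end{equation}
If $K_t$ were compact, its strictly decreasing volume would force $b(e)=0$. But a nonempty compact set is not invariant under a nonzero translation. So a compact flow has $\Pi=I$.

(b) Let two flows have the same $Q$, and apply Proposition \ref{lead} (leading mode). The cases $l=1,2$ are excluded by \eqref{exp}. The limits \eqref{defB} agree, so $\Pi(U^1-U^2)\Pi=o(\tau^{-2})$, which excludes $l=3$. Therefore
\begin{equation}\label{four}
w/g_4\to\la z_0,\theta\ra+\la e,y\ra\qquad\text{for some }z_0\in\R^{m+1},\ e\in\ker\Pi .
\end{equation}
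For ovals $\ker\Pi=0$, so Corollary \ref{remove} shows that the flows differ by a space-time translation.

Now let $S\in O(k)\times O(m+1)$ preserve $Q$. Then $SK_t$ is a space-time translate of $K_t$, and comparing volumes shows that the time shift vanishes. Taking $S=-I$, we see that the sets $K_t$ have a common center of symmetry, which we move to the origin. Then $SK_t$ and $K_t$ are both symmetric about the origin, so they are equal.

(c) Existence is Proposition \ref{exist}. The second assertion follows from (b) and the transformation rules for $Q$, since an orthogonal map that preserves the asymptotic cylinder lies in $O(k)\times O(m+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ell}]
The subsequential limits in Proposition \ref{exist} are symmetric about the origin. By Theorem \ref{main}(b), they differ only by time shifts. By \eqref{diam}, there is a number $V$ larger than the volume of each of the flows at the time corresponding to $\tau_0$, and the time at which the volume equals $V$ is bounded independently of $s$. Shift that time to $0$. Then all subsequential limits agree on $(-\infty,0]$, so the whole family converges.
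\end{proof}

\begin{proof}[Proof of Theorem \ref{noncpt}]
The function $b(e)$ in \eqref{period} is additive on $\ker Q$. By \eqref{trans},
\[
b(e)=\lim_{\tau\to-\infty}2\exp(-\tau)\big(v(-\exp(\tau/2)e,\theta,\tau)-v(0,\theta,\tau)\big).
\]
So it is measurable, and hence linear. Write $b(e)=\la b,e\ra$.

For $|e|\le1$, the estimates \eqref{eqw} for the pair $K_t+e$ and $K_{t-\la b,e\ra}$ hold up to a time $\tau_*$ independent of $e$. They give $W'\le CW$. Since $W=0$ near $-\infty$, it follows that $W=0$ up to $\tau_*$. Thus \eqref{period} holds on a time interval independent of $e$ for $|e|\le1$, and iteration gives the identity in the theorem.

If $b\ne0$, this identity says that $K_t$ translates with velocity $-b/|b|^2$. If $b=0$, then $K_t$ splits off $\ker Q$, and the other factor is compact by the argument for \eqref{diam}.

Finally, let two flows have the same $Q$ and $b$. The derivation of \eqref{four} did not use compactness. For the vector $e$ in \eqref{four}, the unrenormalized radius of either flow satisfies $\partial_er=\la b,e\ra\partial_tr$. So $\partial_ev^i=g_4\big(-\frac12\la b,e\ra+o(1)\big)$ for $i=1,2$. Hence $\partial_ew=o(g_4)$, which means that $e=0$. Corollary \ref{remove} completes the proof.
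\end{proof}

\begin{proof}[Proof of Corollary \ref{clv}]
By \cite[Sections 2 and 3]{CLV}, a convex, noncollapsed, uniformly two-convex ancient solution is uniformly parabolic. Moreover, either it is a shrinking sphere, or every sequence of its blowdowns subconverges smoothly to a self-similarly shrinking cylinder $\R\times S^{n-1}$. So a compact solution other than the sphere is an ancient oval with $k=1$. Its bending matrix is a positive number, which a parabolic dilation makes equal to $1$. Now apply Theorem \ref{main}(b).
\end{proof}

\begin{thebibliography}{CDDHS}

\bibitem[An94]{An94} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space}, Calc. Var. PDE 2 (1994).

\bibitem[An07]{An07} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. 608 (2007).

\bibitem[An12]{An12} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012).

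\bibitem[ADS1]{ADS1} S. Angenent, P. Daskalopoulos, N. Sesum, \emph{Unique asymptotics of ancient convex mean curvature flow solutions}, J. Differential Geom. 111 (2019).

\bibitem[ADS2]{ADS2} S. Angenent, P. Daskalopoulos, N. Sesum, \emph{Uniqueness of two-convex closed ancient solutions to the mean curvature flow}, Ann. of Math. 192 (2020).

\bibitem[BL1]{BL1} R. Bamler, Y. Lai, \emph{The PDE-ODI principle and cylindrical mean curvature flows}, arXiv:2512.25050.

\bibitem[BL2]{BL2} R. Bamler, Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[BC]{BC} S. Brendle, K. Choi, \emph{Uniqueness of convex ancient solutions to mean curvature flow in $\R^3$}, Invent. Math. 217 (2019).

\bibitem[BH]{BH} S. Brendle, G. Huisken, \emph{A fully nonlinear flow for two-convex hypersurfaces in Riemannian manifolds}, Invent. Math. 210 (2017).

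\bibitem[BK]{BK} J. Bricmont, A. Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity 7 (1994).

\bibitem[CDDHS]{CDDHS} B. Choi, P. Daskalopoulos, W. Du, R. Haslhofer, N. Sesum, \emph{Classification of bubble-sheet ovals in $\R^4$}, Geom. Topol. 29 (2025).

\bibitem[CDZ26]{CDZ} B. Choi, W. Du, Z. Zhao, \emph{Classification of ancient ovals in higher dimensional mean curvature flow}, arXiv:2601.09441.

\bibitem[CDZ25]{CDZhu} B. Choi, W. Du, J. Zhu, \emph{Rigidity of ancient ovals in higher dimensional mean curvature flow}, arXiv:2504.09741.

\bibitem[CH]{CH} K. Choi, R. Haslhofer, \emph{Ancient cylindrical flows with fast or slow convergence}, arXiv:2608.30787.

\bibitem[CHH]{CHH} K. Choi, R. Haslhofer, O. Hershkovits, \emph{The linearized translator equation and applications}, preprint (2025).

\bibitem[CLV]{CLV} A. Cogo, S. Lynch, O. Vi\v c\'anek Mart\'inez, \emph{Rotational symmetry of ancient solutions to fully nonlinear curvature flows}, arXiv:2310.08301.

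\bibitem[CIL]{CIL} M. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[DH1]{DH} W. Du, R. Haslhofer, \emph{On uniqueness and nonuniqueness of ancient ovals}, arXiv:2105.13830.

\bibitem[DH2]{DH2} W. Du, R. Haslhofer, \emph{Hearing the shape of ancient noncollapsed flows in $\R^4$}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[DZ]{DZ} W. Du, J. Zhu, \emph{Spectral quantization for ancient asymptotically cylindrical flows}, arXiv:2211.02595.

\bibitem[HH]{HH} R. Haslhofer, O. Hershkovits, \emph{Ancient solutions of the mean curvature flow}, Comm. Anal. Geom. 24 (2016).

\bibitem[HK]{HK} R. Haslhofer, B. Kleiner, \emph{Mean curvature flow of mean convex hypersurfaces}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[LZ]{LZ} P. Lu, J. Zhou, \emph{Ancient solutions for Andrews' hypersurface flow}, arXiv:1812.04926.

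\bibitem[MZ]{MZ} F. Merle, H. Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997).

\bibitem[RS]{RS} S. Risa, C. Sinestrari, \emph{Non-homothetic convex ancient solutions for flows by high powers of curvature}, arXiv:2203.05259.

\bibitem[Tso]{Tso} K. Tso, \emph{Deforming a hypersurface by its Gauss--Kronecker curvature}, Comm. Pure Appl. Math. 38 (1985).

\bibitem[Wa]{Wa} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013); arXiv:1111.5888.

\bibitem[Wh]{Wh} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).

\end{thebibliography}

\end{document}
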